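\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{{\mathbb T^2}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\mob}{\mathbf m}
\newcommand{\s}{\mathbf s}

\title[From Stokes flow to the thin film equation]{The thin film equation with moving contact lines obtained from three-dimensional Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the thin film equation with Navier slip from the three-dimensional Stokes equations with a free surface, allowing dry regions and moving contact lines. If the slope of a completely wetting film stays bounded (it need not be small), then a subsequence of the rescaled heights converges, globally in time, to a weak solution with zero contact angle. Neither a lower bound on the thickness nor regularity of the limit is assumed. The proof rests on an entropy estimate for the Stokes problem itself that is uniform in the aspect ratio. We also construct global solutions of an implicit time discretization that has the slope bound built in. For these, the convergence is unconditional.
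\end{abstract}

\maketitle

\section{Introduction}

\subsection{The PDE}
The thin film equation
\begin{equation}\label{tfe}
\partial_t h+\dv\big(\mob(h)\nabla\Delta h\big)=0,\qquad \mob(h)=h^2+\tfrac{\alpha_0}{3}h^3,\quad\alpha_0\ge0,
\end{equation}
is the standard model for a viscous liquid that spreads under surface tension. We consider it on the torus $\T=\R^2/\mathbb Z^2$. For non-negative weak solutions, see \cite{BF,BBD,BP} in one and \cite{DGG} in several dimensions.

The equation is meant to approximate the following problem. A liquid of unit viscosity and unit surface tension fills the region $\{0<y<H(t,x)\}$. Its velocity $\mathbf u$ and its stress $\Sigma=\nabla\mathbf u+\nabla\mathbf u^T-p\,\mathrm{Id}$ satisfy
\begin{equation}\label{stokes}
\begin{aligned}
&\dv\Sigma=0,\quad \dv\mathbf u=0&&\text{in the liquid},\\
&\mathbf u_3=0,\quad (\mathbf u_1,\mathbf u_2)=b\,\partial_y(\mathbf u_1,\mathbf u_2)&&\text{on the wetted substrate},\\
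&\Sigma\nu=\dv\Big(\frac{\nabla H}{\sqrt{1+|\nabla H|^2}}\Big)\nu,\quad \partial_tH=\mathbf u_3-(\mathbf u_1,\mathbf u_2)\cdot\nabla H&&\text{on the free surface}.
\end{aligned}
\end{equation}
Here $\nu$ is the upward normal and $b>0$ is the slip length. Without slip, a contact line cannot move at finite dissipation \cite{HS}. We treat complete wetting, where the free surface meets the substrate tangentially.

\subsection{The lubrication approximation}
For $H=\eps h$ with $\eps\ll1$, a formal expansion leads from \eqref{stokes} to \eqref{tfe}, see \cite{ODB}. Rigorous results are of two kinds.

For Stokes flow, G\"unther and Prokert \cite{GP} justified the expansion for smooth and strictly positive films, which have no contact line. With contact lines, the limit has been carried out for planar Darcy flow, which leads to the one-dimensional equation with linear mobility. Giacomelli and Otto \cite{GO} proved convergence of solutions with zero contact angle, assuming that these exist as graphs. Kn\"upfer and Masmoudi \cite{KM} obtained well-posedness and convergence near a wedge with positive angle. For Stokes flow with Navier slip, a linear theory on a wedge has been developed in \cite{Wedge}.

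We are not aware of an earlier derivation of \eqref{tfe} from \eqref{stokes} that allows for contact lines, even in the planar case.

\subsection{Motivation for this work}
Our starting point is the paper \cite{MP} by Matthes and Pazukhina. It obtains the one-dimensional thin film equation with linear mobility as a limit of variational problems, and gets compactness from a variation along the heat flow. Like the other approximations used in the existence theory, this one takes the lubrication form of the dissipation as given. We ask for convergence of the approximation that defines the model, namely the flow of the liquid.

The difficulty lies in the nearly dry region. The energy bound does not rule out a large number of tiny droplets with rescaled slopes of order one. These would be invisible in the limit of $h$, but they would exert a capillary stress and change the contact angle. For \eqref{tfe}, such behaviour is excluded by entropy estimates \cite{BBD,BP,DGG}. The idea of proving an entropy estimate before passing to the limit is due to \cite{GO}. For Stokes flow, it requires a test velocity proportional to $\nabla h$, and that field is too rough.

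We use instead the gradient of a function $v$ obtained by smoothing $h$ on the scale of the local film thickness. We define $v$ through a resolvent equation. The smoothing error then contributes a term of good sign, which absorbs the commutators and the viscous stresses neglected in lubrication theory.

\subsection{The Stokes problem as gradient flow}
Put $H=\eps h$, $y=\eps z$ and $\mathbf u=\eps^2b\,(u,\eps w)$ with $u\in\R^2$, and measure time in units of $(\eps^2b)^{-1}$. Two parameters remain:
\[
\alpha=\eps/b,\qquad\beta=\eps b,\qquad\text{so that}\quad\alpha\beta=\eps^2 .
\]
We fix a number $L\ge1$, which may be arbitrarily large, and consider heights in
\[
\K=\big\{h\in W^{1,\infty}(\T):\ \eps|\nabla h|\le L\big\}.
\]
The energy is the excess area,
\[
\E_\eps(h)=\int F(\nabla h)\dd x,\qquad F(p)=\eps^{-2}\big(\sqrt{1+\eps^2|p|^2}-1\big),
\]
and $\kappa=\dv F'(\nabla h)$ is the rescaled curvature.

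Let $h\ge0$ and $\Omega=\{0<z<h(x)\}$. A velocity $(u,w)\in H^1(\Omega)$ is \emph{admissible} if $\dv u+\partial_zw=0$, if $w=0$ on the wetted substrate, and if the trace $u_0$ of $u$ there is square integrable. We set $u_0=0$ on $\{h=0\}$. With the shear stress $\s=\alpha^{-1}(\partial_zu+\eps^2\nabla w)$, the viscous form is
\[
\B(u,w;\varphi,\chi)=\int u_0\cdot\varphi(x,0)\dd x+\int_\Omega\Big[\s\cdot(\partial_z\varphi+\eps^2\nabla\chi)+2\beta\big(Du:D\varphi+\partial_zw\,\partial_z\chi\big)\Big]\dd x\dd z .
\]
The dissipation is $\D=\B(u,w;u,w)$, and the flux is $J=\int_0^hu\dd z$.

A \emph{test field} is a pair of $\varphi\in C^\infty(\T\times\R;\R^2)$ and $\chi=-\int_0^z\dv\varphi$. The negative variation of $\E_\eps$ along it is
\begin{equation}\label{defA}
\A(h;\varphi,\chi)=\int\big[F'(\nabla h)\otimes\nabla h-F(\nabla h)\mathrm{Id}\big]:\nabla[\varphi(x,h)]-F'(\nabla h)\cdot\nabla[\chi(x,h)]\dd x .
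\end{equation}
For $h\in\K\cap W^{2,1}$, an integration by parts gives
\begin{equation}\label{Akappa}
\A(h;\varphi,\chi)=\int\kappa\,(\chi-\varphi\cdot\nabla h)\big|_{z=h}\dd x=-\int\kappa\,\dv\int_0^h\varphi\dd z\dd x .
\end{equation}

A \emph{Stokes state} consists of a non-negative $h\in\K\cap W^{2,1}(\T)$ and an admissible velocity such that
\begin{equation}\label{balance}
\B(u,w;\varphi,\chi)=\A(h;\varphi,\chi)\qquad\text{for all test fields}.
\end{equation}
This is the weak form of the force balance in \eqref{stokes}. The condition $h\in W^{2,1}(\T)$ excludes a kink at the contact line, and so encodes the zero contact angle.

We allow small errors in the kinematic condition, in order to include time discretizations. Given $\tau>0$, let $\bar t=\tau\lceil t/\tau\rceil$; for $\tau=0$, let $\bar t=t$. A \emph{Stokes flow with lag $\tau\ge0$ and defect $\omega\ge0$} is a curve $h:[0,\infty)\to\K$ of non-negative functions of constant mass, together with velocities that depend measurably on time, such that:
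\begin{enumerate}
\item[(F1)] $(h,u,w)(t)$ is a Stokes state for almost every $t$;
\item[(F2)] $\E_\eps(h(t))+\int_{\bar s}^{\bar t}\D\dd t'\le\E_\eps(h(s))$ for all $0\le s\le t$;
\item[(F3)] $\big|\int(h(t)-h(0))\phi\dd x-\int_0^{\bar t}\int J\cdot\nabla\phi\dd x\dd t'\big|\le\omega(1+t)\|\phi\|_{C^2}$ for all $t\ge0$ and $\phi\in C^2(\T)$.
\end{enumerate}
Exact solutions of \eqref{stokes} with $|\nabla H|\le L$ correspond to $\tau=\omega=0$.

\subsection{Main results}
We let $\eps\to0$ along a sequence, and assume
\begin{equation}\label{regime}
\alpha\to\alpha_0\in[0,\infty),\qquad\beta\to0 .
\end{equation}
This covers all slip lengths with $\eps\lesssim b\ll\eps^{-1}$. For $\beta$ of order one, formal asymptotics lead to a different model \cite{MWW}. The limiting energy and dissipation are
\[
\E(h)=\frac12\int|\nabla h|^2\dd x,\qquad\D_0(h)=\int_{\{h>0\}}\mob(h)|\nabla\Delta h|^2\dd x .
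\]

\begin{theorem}\label{thm:limit}
Assume \eqref{regime}. Let $h^\eps$ be Stokes flows whose lags and defects tend to zero. Suppose that $h^\eps(0)\to h^0$ in $L^2(\T)$ and that $\E_\eps(h^\eps(0))$ is bounded. Then, along a subsequence,
\[
h^\eps\to h\quad\text{strongly in }L^\infty_\loc\big([0,\infty);L^2(\T)\big)\text{ and in }L^2_\loc\big([0,\infty);H^1(\T)\big).
\]
The limit $h\ge0$ is continuous in $L^2$ and bounded in $H^1$. It has the following properties.
\begin{enumerate}
\item[(a)] For almost every $t$, the function $h(t)$ is continuous, and $\nabla^2h(t)$ and $\nabla\Delta h(t)$ are locally square integrable on $\{h(t)>0\}$. Moreover $\int_0^\infty\D_0(h)\dd t<\infty$, and for each $T>0$,
\begin{equation}\label{zeroangle}
\int_0^T\Big(\int|\nabla h^{2/3}|^4\dd x+\int_{\{h>0\}}h^{2/3}|\nabla^2h|^2\dd x\Big)\dd t<\infty .
\end{equation}
\item[(b)] $h$ solves \eqref{tfe}: for all $t\ge0$ and $\phi\in C^\infty(\T)$,
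\[
\int(h(t)-h^0)\phi\dd x=\int_0^t\int_{\{h>0\}}\mob(h)\nabla\Delta h\cdot\nabla\phi\dd x\dd t'.
\]
\item[(c)] $\E(h(t))+\int_s^t\D_0(h)\dd t'\le\E(h(s))$ for almost every $s$ and all $t\ge s$. This includes $s=0$ if $\E_\eps(h^\eps(0))\to\E(h^0)$.
\item[(d)] $h(t)\to\int h^0\dd x$ in $H^1(\T)$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

Estimate \eqref{zeroangle} is the usual weak form of the zero contact angle condition: it fails for profiles that vanish linearly along a curve. By (d), the limit film invades the initially dry region.

Theorem \ref{thm:limit} does not assert that exact Stokes flows exist globally with bounded slope, and we do not prove that. To obtain a statement without this hypothesis, we discretize in time. For positive $h\in\K\cap H^2$, the balance \eqref{balance} determines the velocity, and hence the flux $J[h]$. Given $\tau,\delta\in(0,1]$, consider the scheme
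\begin{equation}\label{scheme}
\int\big(h^n-h^{n-1}+\tau\dv J[h^n]-\tau\delta\Delta h^n\big)(\tilde h-h^n)\dd x\ge0\qquad\text{for all }\tilde h\in\K .
\end{equation}
As long as the slope stays below $L$, this is the implicit Euler method for \eqref{stokes} with an artificial diffusion $\delta$, which may be arbitrarily small. When the slope reaches $L$, mass is redistributed as in sandpile models \cite{Prig}.

\begin{theorem}\label{thm:scheme}
Let $h^0\in\K$ be non-negative with positive mass. There are positive $h^n\in\K\cap H^2(\T)$, $n\ge1$, that solve \eqref{scheme}. The interpolation $h(t)=h^{\lceil t/\tau\rceil}$ is a Stokes flow with lag $\tau$ and defect $\omega\le C(\sqrt\eps+\delta)$. The constant $C$ depends only on $L$ and on upper bounds for $\alpha$, the mass and $\E_\eps(h^0)$.
\end{theorem}

Every non-trivial, non-negative $H^1$ function is a limit of such data with convergent energies, by mollification. Theorem \ref{thm:limit} thus applies to the scheme for all these initial data, with no relation between the rates at which $\eps$, $\tau$ and $\delta$ vanish. Partial wetting and uniqueness of the limit are not addressed here.

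\subsection{Plan of the paper}
Section \ref{sec:apriori} contains the entropy estimate and a decomposition of the flux. Theorem \ref{thm:limit} is proved in Section \ref{sec:limit}, and Theorem \ref{thm:scheme} in Section \ref{sec:scheme}. Two integral estimates are deferred to the appendices.

\subsection{Notation}
The operators $\nabla$, $\dv$, $\Delta$ act on $x$ only, and $D$ is the symmetric part of $\nabla$. Integrals without a domain are over $\T$, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. We assume $\eps\le1$. For an admissible velocity, put
\[
\varrho=\alpha|\s|^2+2\beta\big(|Du|^2+(\partial_zw)^2\big),\qquad\rho(x)=\int_0^{h(x)}\varrho\dd z .
\]
Then $\D=\|u_0\|_2^2+\|\rho\|_1$. Since $\alpha\beta=\eps^2$,
\begin{equation}\label{dens}
\eps|\s|+\beta|Du|+\beta|\partial_zw|\le C\sqrt{\beta\varrho},\qquad
\alpha|\s|+\eps|Du|+\eps|\partial_zw|\le C\sqrt{\alpha\varrho}.
\end{equation}

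\section{A priori estimates}\label{sec:apriori}

Throughout this section, $(h,u,w)$ is a Stokes state.

\subsection{Entropy estimate}
For $\eta>0$ and $0<\gamma\le1/(16L)$, put $g=h+\eta$ and $\ell=\gamma\eps g$. Let $v$ be the periodic solution of
\begin{equation}\label{resolvent}
v-\ell^2\Delta v=g .
\end{equation}
Since $\ell$ is positive and Lipschitz, $v$ exists and lies in $W^{3,p}(\T)$ for every $p<\infty$. We write
\[
r=g-v=-\ell^2\Delta v,\qquad V=v+\beta^3,\qquad f=V^{-1/3},\qquad k=vf,
\]
and define
\[
\I=\int\Big[k\,\frac{|\nabla r|^2}{\ell^2}+k\,|\nabla^2v|^2+V^{-4/3}|\nabla v|^4\Big]\dd x .
\]

\begin{proposition}\label{prp:entropy}
There are constants $\gamma$ and $C$, depending only on $L$, such that for every Stokes state and all sufficiently small $\eta>0$,
\[
\I\le C\big(\D^{2/3}+\D+\eps\big).
\]
\end{proposition}

The proof needs two lemmas. Until its end, $c_0$ and $C$ denote positive constants that depend only on $L$.

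\begin{lemma}\label{lem:barrier}
We have $|r|\le8L\ell/\eps\le g/2$ and $\eps|\nabla v|\le C$.
\end{lemma}

\begin{proof}
Extend all functions periodically to $\R^2$, and fix $x_0$. Let $\ell_0=\ell(x_0)$ and $R=(16\ell_0^2+|x-x_0|^2)^{1/2}$. Since $|\nabla\ell|\le\gamma L\le1/16$, we have $\ell\le R/2$. Also $0\le\Delta R\le2/R$. Hence $W=g(x_0)+2LR/\eps$ satisfies
\[
W-\ell^2\Delta W\ge g(x_0)+LR/\eps\ge g .
\]
As $W\to\infty$ at infinity, the maximum principle gives $v\le W$. In particular $v(x_0)\le g(x_0)+8L\ell_0/\eps$. The lower bound follows in the same way.

On the ball of radius $\ell_0$ around $x_0$, we now have $|v-g(x_0)|\le C\ell_0/\eps$ and $|\Delta v|=|r|/\ell^2\le C/(\eps\ell_0)$. The interior gradient estimate for Poisson's equation yields $|\nabla v(x_0)|\le C/\eps$.
\end{proof}

In particular $g/2\le v\le3g/2$, so $gf$ is comparable to $k$.

We test \eqref{balance} with the plug flow
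\[
\varphi=\phi(x),\qquad\chi=-z\dv\phi,\qquad\text{where}\quad\phi=f\nabla v .
\]
This is allowed by density, since $\phi\in H^2(\T)$. For such fields, \eqref{defA} takes the form
\begin{equation}\label{Aplug}
\A(h;\phi)=\int hF'(\nabla h)\cdot\nabla\dv\phi+S(\nabla h):\nabla\phi\dd x,
\end{equation}
where $S(p)=(p\cdot F'(p)-F(p))\mathrm{Id}+F'(p)\otimes p$. Note that $|F'(p)|\le|p|$, $0<F''\le\mathrm{Id}$ and $|S'(p)|\le C|p|$. Moreover $F''(p)\ge c_0\mathrm{Id}$ in the range $\eps|p|\le C$.

Abbreviate
\[
a=\frac{|\nabla r|}{\ell},\qquad d=|\nabla^2v|+\frac{|\nabla v|^2}{V}.
\]
Since $k/V^2\le V^{-4/3}$, we have
\begin{equation}\label{ad}
\int gf\,(a^2+d^2)\dd x\le C\I .
\end{equation}

Differentiating $\Delta v=-r/\ell^2$ gives $\nabla\Delta v=-\nabla r/\ell^2-2\Delta v\,\nabla\ell/\ell$. Further, $\dv\phi=f\Delta v-\frac13f|\nabla v|^2/V$. By Lemma \ref{lem:barrier}, both $|\nabla\ell|/\ell$ and $|\nabla v|/V$ are at most $C\gamma/\ell$. Therefore
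\begin{equation}\label{phi}
|\nabla\phi|\le Cfd,\qquad\Big|\nabla\dv\phi+f\frac{\nabla r}{\ell^2}\Big|\le C\gamma\,\frac{fd}{\ell}.
\end{equation}

\begin{lemma}\label{lem:coercive}
If $\gamma$ is small enough, depending only on $L$, then $-\A(g;\phi)\ge c_0\I$.
\end{lemma}

\begin{proof}
We first evaluate \eqref{Aplug} at the smooth height $v$. As a function of $v$, the weight $k=V^{2/3}-\beta^3V^{-1/3}$ satisfies $k''\le-\frac29V^{-4/3}$. By \eqref{Akappa} and Lemma \ref{lem:integral} in the appendix,
\begin{equation}\label{smoothpart}
-\A(v;\phi)=\int\dv F'(\nabla v)\,\dv(k\nabla v)\dd x\ge c_0\int k|\nabla^2v|^2+V^{-4/3}|\nabla v|^4\dd x .
\end{equation}

To compare with $\A(g;\phi)$, write
\[
gF'(\nabla g)-vF'(\nabla v)=gY+rF'(\nabla v),\qquad Y=F'(\nabla g)-F'(\nabla v).
\]
Both $\eps|\nabla g|$ and $\eps|\nabla v|$ are at most $C$, and $\ell/\eps=\gamma g$. Hence
\begin{gather*}
Y\cdot\nabla r\ge c_0\ell^2a^2,\qquad|Y|\le\ell a,\\
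|rF'(\nabla v)|\le\ell^2|\Delta v||\nabla v|\le C\gamma g\ell d,\qquad
|S(\nabla g)-S(\nabla v)|\le C\eps^{-1}|\nabla r|= C\gamma ga .
\end{gather*}
Inserting these bounds and \eqref{phi} into \eqref{Aplug}, we obtain
\[
\A(g;\phi)-\A(v;\phi)\le-c_0\int gfa^2\dd x+C\gamma\int gf(a^2+d^2)\dd x .
\]
Together with \eqref{smoothpart} and \eqref{ad}, this gives $-\A(g;\phi)\ge(c_0-C\gamma)\I$, where neither constant depends on $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:entropy}]
Fix $\gamma$ as in Lemma \ref{lem:coercive}. By \eqref{Aplug},
\[
\A(g;\phi)-\A(h;\phi)=-\eta\int\kappa\dv\phi\dd x .
\]
Lemma \ref{lem:barrier} gives $|\dv\phi|\le C'(1+1/g)$, where $C'$ depends on $\eps$ and $\beta$ but not on $\eta$. Since $h\in W^{2,1}$, the curvature $\kappa$ is integrable and vanishes almost everywhere on $\{h=0\}$. As $\eta/g\le1$ tends to zero on $\{h>0\}$, dominated convergence yields $\eta\int|\kappa\dv\phi|\dd x\to0$ as $\eta\to0$. So for small $\eta$, Lemma \ref{lem:coercive} and \eqref{balance} imply
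\begin{equation}\label{tested}
c_0\I\le\eps+\big|\B(u,w;\phi,-z\dv\phi)\big| .
\end{equation}

The friction term in $\B$ is bounded by
\[
\|u_0\|_2\,\|f\nabla v\|_4\le\D^{1/2}\I^{1/4}.
\]
For the bulk terms, integrate in $z$ and use \eqref{dens} and \eqref{phi}. They are bounded by
\[
C\int\sqrt{\beta h\rho}\,\big(|\nabla\phi|+\eps h|\nabla\dv\phi|\big)\dd x\le C\int\sqrt{\beta g\rho}\,f\,(a+d)\dd x .
\]
Now $\beta f\le1$, by the definition of $V$. By the Cauchy--Schwarz inequality and \eqref{ad}, the last integral is at most $C\D^{1/2}\I^{1/2}$. The claim follows from \eqref{tested} by Young's inequality.
\end{proof}

\subsection{Decomposition of the flux}
The lubrication part of the flux is
\[
J_0=hu_0+\alpha\int_0^h(h-z)\,\s\dd z .
\]

\begin{lemma}\label{lem:flux}
For all $\zeta\in C^1(\T;\R^2)$,
\[
\|J_0\|_1\le C\sqrt\D,\qquad\Big|\int(J-J_0)\cdot\zeta\dd x\Big|\le C\sqrt{\eps\D}\,\|\zeta\|_{C^1}.
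\]
The constant depends only on $L$ and on upper bounds for $\alpha$ and $\|h\|_{H^1}$.
\end{lemma}

\begin{proof}
By \eqref{dens}, $|J_0|\le h|u_0|+Ch^{3/2}\sqrt\rho$. This gives the first bound, since $H^1(\T)$ embeds into every $L^p$ with $p<\infty$.

Next, $J=hu_0+\int_0^h(h-z)\partial_zu\dd z$ and $\partial_zu=\alpha\s-\eps^2\nabla w$. The factor $h-z$ vanishes on the free surface, so in the sense of distributions,
\[
J-J_0=\eps^2\nabla h\int_0^hw\dd z-\eps^2\nabla\int_0^h(h-z)w\dd z .
\]
Since $w=0$ at $z=0$, \eqref{dens} gives $\eps|w|\le C\sqrt{h\rho}$. Thus
\[
\Big|\int(J-J_0)\cdot\zeta\dd x\Big|\le C\|\zeta\|_{C^1}\sqrt\D\,\Big(\int\eps^2|\nabla h|^2h^3+\eps^2h^5\dd x\Big)^{1/2}.
\]
To conclude, use $\eps^2|\nabla h|^2\le L\eps|\nabla h|$.
\end{proof}

\section{Limit of vanishing aspect ratio}\label{sec:limit}

\subsection{The limit at a fixed time}

\begin{proposition}\label{prp:static}
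Assume \eqref{regime}. Let $(h^\eps,u^\eps,w^\eps)$ be Stokes states with bounded dissipations $\D^\eps$, and let $h^\eps\to h$ in $L^2(\T)$. Put $\D_*=\liminf\D^\eps$. Then $h^\eps\to h$ in $W^{1,3}(\T)$, and
\begin{equation}\label{staticreg}
\int|\nabla h^{2/3}|^4\dd x+\int_{\{h>0\}}h^{2/3}|\nabla^2h|^2\dd x\le C\big(\D_*^{2/3}+\D_*\big),
\end{equation}
where $C$ depends only on $L$. Moreover $\nabla\Delta h\in L^2_\loc(\{h>0\})$ and $\D_0(h)\le\D_*$, and
\begin{equation}\label{staticflux}
J_0^\eps\rightharpoonup\mathbf 1_{\{h>0\}}\mob(h)\nabla\Delta h\qquad\text{in }L^2(\T).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Compactness.} Apply Proposition \ref{prp:entropy} with some $\eta\le\eps$. We drop the index $\eps$ on $v$, $r$, $V$ and $k$. The quantities $\I$ are bounded, and so is the mass of $V$. Hence $V^{2/3}$ is bounded in $W^{1,4}(\T)$. By Morrey's embedding, $v$ is bounded in $W^{1,4}$ and in $L^\infty$. In particular $h^\eps\le2v\le C$ and $v\le Ck$.

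The first two terms of $\I$ now give
\[
\|\nabla r\|_2^2=\int\ell^2a^2\dd x\le C\eps^2,\qquad\|r\|_2^2=\int\ell^4(\Delta v)^2\dd x\le C\eps^4 .
\]
As $|\nabla r|\le C/\eps$, it follows that $\|\nabla r\|_3^3\le C\eps$. Hence $r\to0$ in $W^{1,3}$, and $v\to h$ uniformly. Lower semi-continuity then yields \eqref{staticreg}.

Next, $v^2$ is bounded in $H^2(\T)$, so $v\nabla v\to h\nabla h$ in $L^2$. Therefore $\nabla v\to\nabla h$ in measure on $\{h>0\}$. On the dry set, $\nabla h=0$ almost everywhere, and
\[
\int_{\{h=0\}}|\nabla v|^4\dd x\le\I\,\sup_{\{h=0\}}V^{4/3}\to0 .
\]
Since $\nabla v$ is bounded in $L^4$, it converges to $\nabla h$ in $L^3$. Thus $h^\eps\to h$ in $W^{1,3}$, and also uniformly.

\emph{Limit of the force balance.} Take a test field whose support in $x$ is a compact subset of $\{h>0\}$. The integrand in \eqref{defA} converges in measure and is bounded by $C(1+|\nabla h^\eps|^3)$. So $\A(h^\eps;\varphi,\chi)$ converges to the same expression for $h$, with $F(p)$ replaced by $|p|^2/2$. We may integrate by parts as in \eqref{Akappa}, because $h\in H^2_\loc(\{h>0\})\cap W^{1,4}$.

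By \eqref{dens}, the terms of $\B$ that carry a factor $\eps^2$ or $\beta$ are $O(\sqrt\beta)$. Hence
\begin{equation}\label{limitbalance}
\int u_0^\eps\cdot\varphi(x,0)\dd x+\int_{\Omega^\eps}\s^\eps\cdot\partial_z\varphi\dd x\dd z\ \to\ -\int\Delta h\,\dv\int_0^h\varphi\dd z\dd x .
\end{equation}

\emph{Identification of the slip velocity.} Let $u_*$ be a weak $L^2$ limit of $u_0^\eps$ along a subsequence. For $\varphi=\phi(x)$, \eqref{limitbalance} gives
\[
\int u_*\cdot\phi\dd x=-\int\Delta h\,\dv(h\phi)\dd x .
\]
By density, this holds for all $\phi\in W^{1,4}$ with compact support in $\{h>0\}$. Replacing $\phi$ by $\phi/h$, we find that $\nabla\Delta h\in L^2_\loc(\{h>0\})$, and that $u_*=h\nabla\Delta h$ on $\{h>0\}$. If $\alpha_0=0$, then $\alpha\s^\eps\mathbf 1_{\Omega^\eps}\to0$ in $L^2$, and the remaining claims follow.

\emph{Identification of the shear stress.} If $\alpha_0>0$, then $\s^\eps\mathbf 1_{\Omega^\eps}$ is bounded in $L^2$. Any weak limit $\s_*$ vanishes almost everywhere outside $\Omega=\{0<z<h\}$. By \eqref{limitbalance} and the formula for $u_*$,
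\[
\int_\Omega\s_*\cdot\partial_z\varphi\dd x\dd z=\int\nabla\Delta h\cdot\int_0^h\big(\varphi-\varphi(x,0)\big)\dd z\dd x=\int_\Omega(h-z)\nabla\Delta h\cdot\partial_z\varphi\dd x\dd z .
\]
So $\s_*=(h-z)\nabla\Delta h$ in $\Omega$. Since $\int_0^h(h-z)^2\dd z=h^3/3$, we obtain \eqref{staticflux} from the uniform convergence of $h^\eps$. The inequality $\D_0(h)\le\D_*$ follows by weak lower semi-continuity.
\end{proof}

\subsection{The limit of the evolution}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
\emph{Compactness in time.} We have $F(p)\ge c_0|p|^2$ for $\eps|p|\le L$. By (F2) and conservation of mass, $h^\eps(t)$ is bounded in $H^1$ uniformly in $t$, and $\int_0^\infty\D^\eps\dd t\le C$. Lemma \ref{lem:flux} and (F3) give, for $s\le t$,
\[
\Big|\int\big(h^\eps(t)-h^\eps(s)\big)\phi\dd x\Big|\le C\|\phi\|_{C^2}\big(\sqrt{t-s+\tau}+\omega(1+t)\big).
\]
Together with the $H^1$ bound, this makes the curves asymptotically equicontinuous in $L^2$, with values in a compact set. By the Arzel\`a--Ascoli argument, a subsequence converges in $L^2$, locally uniformly in time, to a continuous curve $h$.

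\emph{Proof of (a).} Let $\D_*(t)=\liminf\D^\eps(t)$. By Fatou's lemma, $\D_*\in L^1(0,\infty)$. For almost every $t$, we apply Proposition \ref{prp:static} along a subsequence that attains $\D_*(t)$. Integrating the resulting bounds in time proves (a).

\emph{Strong convergence and proof of (b).} Fix a smooth vector field $\zeta$ on $\T$, and put
\[
X^\eps=\|h^\eps-h\|_{H^1}+\big|\E_\eps(h^\eps)-\E(h)\big|+\Big|\int\big(J_0^\eps-\mathbf 1_{\{h>0\}}\mob(h)\nabla\Delta h\big)\cdot\zeta\dd x\Big| .
\]
Let $\Lambda>0$. For almost every $t$, Proposition \ref{prp:static} applies to every subsequence along which $\D^\eps(t)\le\Lambda$. Hence $X^\eps\mathbf 1_{\{\D^\eps\le\Lambda\}}\to0$ almost everywhere in time. The set $\{\D^\eps>\Lambda\}$ has measure at most $C/\Lambda$. So $X^\eps\to0$ in measure on bounded time intervals.

The first term of $X^\eps$ is uniformly bounded, which gives convergence in $L^2_\loc([0,\infty);H^1)$. The last term is bounded in $L^2(0,\infty)$ by Lemma \ref{lem:flux} and (a), so it tends to zero in $L^1_\loc$. With $\zeta=\nabla\phi$ and Lemma \ref{lem:flux}, we can pass to the limit in (F3). This proves (b).

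\emph{Proof of (c).} Along a further subsequence, $\E_\eps(h^\eps(s))\to\E(h(s))$ for almost every $s$. The integrands $F$ are convex and increase to $|p|^2/2$ as $\eps\searrow0$. Hence $\E(h(t))\le\liminf\E_\eps(h^\eps(t))$ for every $t$. Now (c) follows from (F2), Fatou's lemma and $\D_0(h)\le\D_*$.

\emph{Proof of (d).} By H\"older's inequality and \eqref{staticreg}, for almost every $s$,
\[
\E(h(s))\le C\|h^{1/3}(s)\|_4^2\,\|\nabla h^{2/3}(s)\|_4^2\le C\big(\D_*(s)^{2/3}+\D_*(s)\big)^{1/2}.
\]
Since $\D_*\in L^1(0,\infty)$, the right-hand side is arbitrarily small on sets of positive measure. By (c), $\E(h(t))\to0$. Conservation of mass gives (d).
\end{proof}

\section{Existence of time-discrete flows}\label{sec:scheme}

In this section we prove Theorem \ref{thm:scheme}. We write $X=\K\cap H^{3/2}(\T)$, a closed convex subset of $H^{3/2}$. For $R>1$, the set
\[
\mathcal O_R=\{h\in X:\ \|h\|_{H^{3/2}}<R,\ \min h>1/R\}
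\]
is relatively open in $X$.

\subsection{A single time step}
In this subsection, constants may depend on all parameters of the problem and on $h^{n-1}$.

\begin{lemma}\label{lem:stokes}
For each positive $h\in X$, there is a unique admissible velocity that satisfies \eqref{balance}. On $\overline{\mathcal O_R}$, the map $h\mapsto\dv J[h]$ is bounded into $L^2$ and continuous into $H^{-1}$. If $h\in H^2$, then $\D=-\int\kappa\dv J[h]\dd x$.
\end{lemma}

\begin{proof}
For $h\in\overline{\mathcal O_R}$, the domains $\Omega$ are uniformly Lipschitz. By Korn's inequality, $\B$ is uniformly coercive in $H^1(\Omega)$ on admissible velocities; the friction term controls horizontal translations. Test fields are dense among these velocities, as one sees by reflecting at $z=0$, stretching vertically and mollifying.

The coefficients in \eqref{defA} are bounded in $H^{1/2}(\T)$, and traces of $H^1$ fields on the free surface belong to that space. So $\A(h;\cdot)$ is uniformly bounded on $H^1(\Omega)$. The Lax--Milgram lemma gives a unique velocity, with a uniform $H^1$ bound.

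By incompressibility, $\dv J=(u\cdot\nabla h-w)|_{z=h}$. This yields the $L^2$ bound by the trace theorem, and the formula for $\D$ by \eqref{Akappa}.

Finally let $h_j\to h$ in $\overline{\mathcal O_R}$. Along a subsequence, $\nabla h_j\to\nabla h$ almost everywhere, and bounded $H^1$ extensions of the velocities converge weakly. For a fixed test field we can pass to the limit in \eqref{balance}. The limit is therefore the velocity that belongs to $h$. By compactness of the embedding of $H^1$ into $L^2$, we get $J[h_j]\to J[h]$ in $L^2$.
\end{proof}

For $\vartheta\in[0,1]$, let $(\ref{scheme})_\vartheta$ denote the inequality \eqref{scheme} with $\vartheta J$ in place of $J$.

\begin{lemma}\label{lem:step}
Let $h^{n-1}\in\K$ be non-negative with positive mass. Every positive solution $h\in\K\cap H^2$ of $(\ref{scheme})_\vartheta$ has the same mass as $h^{n-1}$, and satisfies
\begin{equation}\label{stepenergy}
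\E_\eps(h)+\vartheta\tau\D+c_0\tau\delta\|\nabla^2h\|_2^2\le\E_\eps(h^{n-1}).
\end{equation}
Moreover $h\in\mathcal O_R$ for some $R$ that is independent of $h$ and $\vartheta$.
\end{lemma}

\begin{proof}
The choice $\tilde h=h\pm1$ gives conservation of mass.

Modify $F$ outside $\{\eps|p|\le L\}$ so that it is uniformly convex with bounded Hessian. For $\sigma>0$, let $h_\sigma$ solve
\[
h_\sigma-\sigma\dv F'(\nabla h_\sigma)=h .
\]
This resolvent preserves order, and commutes with translations and with addition of constants. Hence $h_\sigma\in\K$. Since $\kappa\in L^2$, the Yosida approximations $(h_\sigma-h)/\sigma$ converge to $\kappa$ in $L^2$ as $\sigma\to0$, see \cite[Proposition 2.6]{Brezis}. Choosing $\tilde h=h_\sigma$, we find
\[
\int\big(h-h^{n-1}+\vartheta\tau\dv J-\tau\delta\Delta h\big)\kappa\dd x\ge0 .
\]
By convexity, $\int(h-h^{n-1})\kappa\dd x\le\E_\eps(h^{n-1})-\E_\eps(h)$. Also
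\[
\int\kappa\Delta h\dd x=\int\tr\big(\nabla^2h\,F''(\nabla h)\,\nabla^2h\big)\dd x\ge c_0\|\nabla^2h\|_2^2 .
\]
With Lemma \ref{lem:stokes}, this proves \eqref{stepenergy}, and hence a bound for $h$ in $H^2$.

For the lower bound, take $\tilde h=h+\sigma/h$. This lies in $\K$ for $0<\sigma\le\min h^2$. We obtain
\[
\tau\delta\|\nabla\log h\|_2^2\le1+\vartheta\tau\,\|J/h\|_2\,\|\nabla\log h\|_2 .
\]
By Lemma \ref{lem:korn} in the appendix and \eqref{stepenergy}, $\vartheta\|J/h\|_2\le C$. So $\|\nabla\log h\|_2\le C$.

As $h$ is bounded and has fixed positive mass, it is bounded below on a set whose measure is bounded below. Poincar\'e's inequality then bounds $\log h$ in $H^1$, and Trudinger's inequality gives $\int h^{-3}\dd x\le C$. Since $h\le\min h+L|x-x_0|/\eps$ around a minimum point $x_0$, this forces $\min h\ge1/C$.
\end{proof}

\begin{proposition}\label{prp:step}
For non-negative $h^{n-1}\in\K$ with positive mass, \eqref{scheme} has a positive solution $h^n\in\K\cap H^2$.
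\end{proposition}

\begin{proof}
For $\psi\in L^2$, let $P\psi$ be the unique $h\in\K$ such that
\[
\int(h-\psi)(\tilde h-h)+\tau\delta\nabla h\cdot\nabla(\tilde h-h)\dd x\ge0\qquad\text{for all }\tilde h\in\K .
\]
The map $P$ is Lipschitz from $H^{-1}$ to $H^1$. The choice $\tilde h=\frac12\big(h(\cdot+y)+h(\cdot-y)\big)$ gives
\[
\tau\delta\|\nabla h(\cdot+y)-\nabla h\|_2\le C|y|\,\|h-\psi\|_2 ,
\]
so $P$ maps bounded sets of $L^2$ to bounded sets of $H^2$.

Take $R$ from Lemma \ref{lem:step}. By Lemma \ref{lem:stokes},
\[
\mathcal T_\vartheta(h)=P\big(h^{n-1}-\vartheta\tau\dv J[h]\big)
\]
defines a continuous map $[0,1]\times\overline{\mathcal O_R}\to X$ with relatively compact range. Its fixed points solve $(\ref{scheme})_\vartheta$, so none lies on the relative boundary of $\mathcal O_R$.

The map $\mathcal T_0$ is constant. Its value is $(1-\tau\delta\Delta)^{-1}h^{n-1}$, because this function belongs to $\K$. It is positive, and so lies in $\mathcal O_R$ by Lemma \ref{lem:step}. By homotopy invariance of the fixed point index on closed convex sets \cite{GD}, $\mathcal T_1$ has a fixed point.
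\end{proof}

\subsection{Consistency}

\begin{proof}[Proof of Theorem \ref{thm:scheme}]
Constants now depend only on the quantities listed in the theorem. Iterate Proposition \ref{prp:step}. Property (F1) holds by construction, and (F2) follows by summing \eqref{stepenergy} with $\vartheta=1$. In particular, $h^n$ is bounded in $H^1$, and $\sum_n\tau\D^n\le C$.

The bound in $L^4$ and the Lipschitz bound $L/\eps$ imply $\|h^n\|_\infty\le C\eps^{-1/3}$. Writing $J^n=J[h^n]$, Lemma \ref{lem:korn} gives
\[
\|J^n\|_2\le C\eps^{-1/2}\sqrt{\D^n}.
\]

Let $Q^n=h^n-h^{n-1}+\tau\dv J^n-\tau\delta\Delta h^n$. For $\|\nabla\phi\|_\infty\le1$, choose $\tilde h=\pm L\phi/\eps$ in \eqref{scheme}. Then
\[
\frac L\eps\Big|\int Q^n\phi\dd x\Big|\le-\int Q^nh^n\dd x\le\frac12\|h^{n-1}\|_2^2-\frac12\|h^n\|_2^2+\tau\|J^n\|_2\|\nabla h^n\|_2 .
\]
Summing over $n\le\bar t/\tau$, we get
\[
\sum_n\Big|\int Q^n\phi\dd x\Big|\le C\eps\big(1+\eps^{-1/2}\sqrt{\bar t}\,\big)\le C\sqrt\eps\,(1+t).
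\]
The diffusion terms contribute at most $C\delta\bar t$ to the left-hand side of (F3). This proves (F3) with $\omega=C(\sqrt\eps+\delta)$.
\end{proof}

\appendix

\section{An integral estimate}

For the Dirichlet energy, the following inequality goes back to the entropy estimates in \cite{DGG}. In two dimensions it extends to the area functional, for arbitrary slopes.

\begin{lemma}\label{lem:integral}
Let $v\in W^{3,4}(\T)$, and let $k$ be smooth, non-negative and concave on the range of $v$. Put $c=(1+\eps^2|\nabla v|^2)^{-1/2}$. Then
\[
\int\dv F'(\nabla v)\,\dv\big(k(v)\nabla v\big)\dd x\ge\int c^3\Big[\frac12k(v)|\nabla^2v|^2-\frac13k''(v)|\nabla v|^4\Big]\dd x .
\]
\end{lemma}

\begin{proof}
Write $p=\nabla v$ and $A=\nabla^2v$. The matrix $F''(p)$ has the eigenvalue $c^3$ along $p$, and $c$ perpendicular to $p$. After two integrations by parts, the left-hand side equals
\[
\int k\tr(AF''A)+k'c^3\,p\cdot Ap\dd x .
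\]
Define the radial function
\[
q(p)=\int_0^1\sigma^2\big(1+\eps^2\sigma^2|p|^2\big)^{-3/2}\dd\sigma .
\]
It satisfies $3q+p\cdot\partial_pq=c^3$. Moreover $c^3/3\le q\le c^2$, since $\sigma^2/(1+\eps^2\sigma^2|p|^2)\le c^2$ for $\sigma\le1$.

In two dimensions, $(\tr A)p-Ap=(\operatorname{cof}A)p$, and this field has divergence $2\det A$. Therefore
\begin{align*}
\dv\big(k'q|p|^2p\big)&=k''q|p|^4+k'\big[q|p|^2\tr A+(c^3-q)\,p\cdot Ap\big],\\
\dv\big(kq\,(\operatorname{cof}A)p\big)&=k'q\big[|p|^2\tr A-p\cdot Ap\big]+k(c^3-q)\det A .
\end{align*}
Subtract these identities and integrate. The left-hand side of the claim becomes
\[
\int k\big[\tr(AF''A)+(c^3-q)\det A\big]-k''q|p|^4\dd x .
\]
We have $|c^3-q|\le c^2$, while $\tr(AF''A)\ge2\sqrt{\det(AF''A)}=2c^2|\det A|$. So the square bracket is at least $\frac12\tr(AF''A)\ge\frac12c^3|A|^2$.
\end{proof}

\section{A Korn-type estimate}

\begin{lemma}\label{lem:korn}
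Let $h\in\K$ be positive and let $(u,w)$ be admissible. Then
\[
\|J/h\|_2\le C\big(1+\|h\|_\infty\big)^{1/2}\sqrt\D ,
\]
where $C$ depends only on $L$ and on an upper bound for $\alpha$.
\end{lemma}

\begin{proof}
Fix a unit vector $e\in\R^2$, and let $\mu=\eps/(2L)$. For $(x,z)\in\Omega$, the points $(x-\mu(z-\sigma)e,\sigma)$ with $0<\sigma<z$ lie in $\Omega$. Along this segment,
\[
(\mu e\cdot\nabla+\partial_z)(u\cdot e+2L\eps w)=\mu\,e\cdot Du\,e+\alpha\,\s\cdot e+2L\eps\,\partial_zw .
\]
By \eqref{dens}, the right-hand side is at most $C\sqrt\varrho$ in modulus. Integrating along the segment, and estimating $\eps w$ along the vertical line, we find almost everywhere
\[
|u(x,z)\cdot e|\le|u_0(x-\mu ze)|+C\int_0^z\sqrt{\varrho(x-\mu(z-\sigma)e,\sigma)}+\sqrt{\varrho(x,\sigma)}\dd\sigma .
\]
Now average over $0<z<h(x)$. The first term is bounded by the Hardy--Littlewood maximal function of $u_0$ in direction $e$, whose $L^2$ norm is at most $C\|u_0\|_2$.

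Extend $\varrho$ by zero. By the Cauchy--Schwarz inequality, the squared average of the second term is at most
\[
C\int_0^{\|h\|_\infty}\int_0^z\varrho(x-\mu(z-\sigma)e,\sigma)+\varrho(x,\sigma)\dd\sigma\dd z .
\]
The integral of this expression over $x\in\T$ is at most $C\|h\|_\infty\D$. Taking for $e$ the two coordinate vectors finishes the proof.
\end{proof}

\end{document}
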